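\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Cu}{{\cup}}
\newcommand{\Ca}{{\cap}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
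\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Khovanov homology for links in Seifert fibered spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite-dimensional bigraded Khovanov homology for links in
every closed oriented Seifert fibered space whose base, with the cone points
removed, has negative Euler characteristic. These manifolds include the
Poincar\'e sphere, all Brieskorn spheres, and all oriented circle bundles over
surfaces of genus at least two. The theory has a skein exact sequence,
categorifies a Laurent polynomial that satisfies the Kauffman bracket
relations, and agrees with ordinary Khovanov homology for links in a ball. It
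is built from colorings of a link diagram by points of the affine
Grassmannian, twisted by a hyperbolic structure on the base, together with a
Dehn filling functor for each singular fiber.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Jones polynomial of a link in $S^3$ is the Euler characteristic of a
finite-dimensional bigraded vector space, its Khovanov homology \cite{Kh}. How
to define such a homology in other 3-manifolds is a long-standing question.
Theories have been given for $I$-bundles over surfaces by Asaeda, Przytycki,
and Sikora \cite{APS}, for $\mathbb{RP}^3$ by Gabrov\v{s}ek \cite{Ga}, for
connected sums of copies of $S^2\times S^1$ by Rozansky \cite{Ro} and Willis
\cite{Wi}, and for connected sums of these manifolds by Du \cite{Du}. Boozer
\cite{Bo} proposed an approach to lens spaces through a partly conjectural
Fukaya category attached to the twice-punctured torus. There are also skein
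lasagna modules \cite{MWW}, which depend on a 4-manifold and need not be
finite-dimensional, and a symplectic invariant of transverse links in fibered
3-manifolds \cite{CHT}. We know of no finite-dimensional Khovanov homology for
arbitrary links in a closed aspherical manifold, or in a homology sphere other
than $S^3$.

We construct one for almost all Seifert fibered spaces. Let $Y$ be a closed
oriented Seifert fibered space, and let $\Sigma$ be its base with an open disk
removed around each cone point. The surface $\Sigma$ need not be orientable.
We prove:

\begin{theorem}\label{thm:main}
Suppose $\chi(\Sigma)<0$. To each framed unoriented link $L$ in $Y$ one can
assign a bigraded $\C$-vector space $\Kh(Y,L)=\bigoplus_{i,w\in\Z}
\Kh^{i,w}(Y,L)$ with the following properties.
\begin{enumerate}
\item It is finite-dimensional, and up to isomorphism it depends only on the
framed isotopy class of $L$.
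\item If $L_A$ and $L_B$ are the two Kauffman smoothings of a crossing of $L$
in any ball in $Y$, there is an exact sequence
\[
\cdots\to\Kh^{i,w+1}(Y,L_B)\to\Kh^{i,w}(Y,L)\to\Kh^{i,w-1}(Y,L_A)\to
\Kh^{i+1,w+1}(Y,L_B)\to\cdots.
\]
\item The empty link has homology $\C$ in bidegree $(0,0)$. If $L$ lies in a
ball, then $\Kh(Y,L)$ is the usual Khovanov homology of $L$ over $\C$. Up to
an overall shift, the usual bidegree $(h,q)$ corresponds to
$(i,w)=(h-q,-2q)$.
\item The Laurent polynomial $\langle L\rangle_Y=\sum(-1)^iA^w\dim
\Kh^{i,w}(Y,L)$ satisfies
\[
\langle L\rangle_Y=A\langle L_A\rangle_Y+A^{-1}\langle L_B\rangle_Y,\qquad
\langle L\sqcup\bigcirc\rangle_Y=(-A^2-A^{-2})\langle L\rangle_Y .
\]
\end{enumerate}
\end{theorem}

The hypothesis holds whenever there are at least three singular fibers, and
whenever the base orbifold is hyperbolic. Every closed oriented Seifert
manifold has a fibration satisfying it, apart from $S^3$, lens spaces,
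$S^2\times S^1$, $\mathbb{RP}^3\#\mathbb{RP}^3$, and some circle bundles over
the torus and the Klein bottle. On the level of Euler characteristics we
obtain:

\begin{corollary}
If $\chi(\Sigma)<0$, the empty link generates a free direct summand of the
Kauffman bracket skein module of $Y$ over $\Z[A^{\pm1}]$.
\end{corollary}

The construction has two steps. In the first, we project the link to $\Sigma$
and color the regions of the diagram by points of the affine Grassmannian.
Locally these colorings are the correspondences that Cautis and Kamnitzer
\cite{CK} use to construct Khovanov homology. Motion along a fiber acts by a
line bundle, as in the affine braid and tangle actions of \cite{BR,AN}.
Globally the construction resembles Turaev's shadow state sum \cite{Tu}, and
the affine Grassmannian has been proposed as a sigma model target for
3-manifold invariants in \cite{GH}. To obtain something finite-dimensional, we
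twist the colorings by the holonomy of a hyperbolic structure on $\Sigma$ and
let this holonomy deform in a suitable formal family.

In the second step we fill in the singular fibers. As in \cite{Bo}, this leads
to a category attached to a torus with two marked points, generated by objects
indexed by a winding number. For each filling slope we construct a
finite-dimensional functor that is invariant under the handle slide (Theorem
\ref{thm:fill}). Its existence comes from a second grading, which is present
only after a degeneration, and a quadratic estimate for that grading. The
triangularity arguments are modeled on those of Bezrukavnikov \cite{Be} for
the Springer resolution.

The construction uses auxiliary choices on $Y$, such as the hyperbolic
structure, which are fixed once and for all. We do not prove independence of
these choices or functoriality under cobordisms. The Euler characteristic is
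one linear functional on the skein module, and does not in general determine
the skein class.

Section \ref{sec:prelim} collects the geometric preliminaries. Section
\ref{sec:sheaves} assigns a sheaf to a link diagram, and Section
\ref{sec:invar} proves its invariance under Reidemeister moves. Section
\ref{sec:fill} constructs the filling functors. Section \ref{sec:links} proves
Theorem \ref{thm:main} and gives examples.

\section{Preliminary material}\label{sec:prelim}

\subsection{Ind-coherent sheaves}

By a \emph{space} we mean a derived ind-scheme over $\C$, locally almost of
finite type, with an action of $\C^*$. Fiber products of spaces are derived.
We write $\cI(X)$ for the dg category of equivariant ind-coherent sheaves on
$X$, and $\omega_X$ for the dualizing sheaf. Thus $\cI(\pt)$ consists of
complexes graded by \emph{weight}, and $\{1\}$ denotes the shift that raises
weights by one. We use the following facts from \cite{GR1,GR2}.
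\begin{itemize}
\item A map $f$ gives continuous functors $f_*$ and $f^!$. They satisfy base
change, and the projection formula for vector bundles.
\item The category $\cI(X)$ is compactly generated by the coherent complexes,
that is, by pushforwards of bounded coherent complexes on closed subschemes.
We have $\cI(X\times X')=\cI(X)\otimes_{\cI(\pt)}\cI(X')$.
\item A map that is an isomorphism on reduced ind-schemes and on tangent
complexes is an isomorphism.
\end{itemize}
All functors below are exact, continuous, and $\cI(\pt)$-linear. For compact
$Z$ we write $\Hom(Z,Z')$ for the complex of morphisms of all weights, graded
by weight. A line bundle or a character also denotes the functor of tensoring
with it.

\subsection{The affine Grassmannian}

Let $\cO=\C[[z]]$ and $\cK=\C((z))$. A \emph{lattice} is a free rank two
$\cO$-submodule $E$ of $\cK^2$ or of $z^{1/2}\cK^2$ with $\wedge^2E=\cO$.
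Lattices form the affine Grassmannian $\Gr$ of $PGL_2$. It is formally smooth,
also as a derived ind-scheme \cite[\S9]{GR1}, with tangent space
$\fsl_2(\cK)/\fsl(E)$ at $E$. We let $\C^*$ act by loop rotation, with
$z^{-k}$ of weight $4k$. We put $E^0=\cO^2$.

Write $E\sim E'$ if $z^{1/2}E'\subset E$. This relation is symmetric and makes
the set of lattices a tree. The pairs $E\sim E'$ form a space $\Fl$, and both
projections $\Fl\to\Gr$ are $\PP^1$-bundles. On $\Fl$ we have the
$SL_2(\cK)$-equivariant line bundle
\[
x(E,E')=(z^{1/2}E'/zE)\{1\}.
\]
Since $\wedge^2(E/zE)$ is trivial, $x(E',E)=x(E,E')^{-1}$. The determinant
line bundle $\lambda$ on $\Gr$, with suitable weights on the two components,
is trivial at $E^0$ and satisfies
\begin{equation}\label{eq:det}
x(E,E')=\lambda(E')\lambda(E)^{-1}.
\end{equation}

On the space of chains $E_0\sim\cdots\sim E_n$ put $x_i=x(E_{i-1},E_i)$. The
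locus $D=\{E_{i-1}=E_{i+1}\}$ is the zero divisor of the natural map
\begin{equation}\label{eq:section}
E_{i+1}/z^{1/2}E_i\to z^{-1/2}E_i/E_{i-1},
\end{equation}
which is a section of $\cN=x_ix_{i+1}^{-1}\{2\}$. Forgetting $E_i$ and
$E_{i+1}$ makes $D$ a $\PP^1$-bundle over the space of chains of length $n-2$.
Its relative canonical bundle is $x_i^2\{-2\}=\cN|_D\{-4\}$.

\subsection{Cups, caps, and twists}\label{ssec:cups}

Suppose that $\iota:D\to X$ is the derived zero locus of a section of a line
bundle $\cN$, and that $q:D\to X'$ is the projectivization of a rank two
bundle. Suppose that $x$ is a line bundle on $X$ such that $x\{-1\}|_D$ is the
tautological line, and that
\[
\omega_q=x^2\{-2\},\qquad \cN|_D=\omega_q\psi
\]
for a character $\psi$. Any base change of a space of chains that preserves
$\iota$ and $q$ is an example, with $x=x_i$ and $\psi=\{4\}$. Define
\[
\Cu=\iota_*x^{-1}q^!,\qquad \Ca=q_*x^{-1}\iota^!.
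\]
These functors preserve coherent complexes. Since $q^!=\omega_qq^*[1]$ and
$\iota^!=\cN\iota^*[-1]$, the adjoints of $\Cu$ are
\begin{equation}\label{eq:adj}
\Cu^R=\Ca\{2\}[-1],\qquad \Cu^L=\Cu^R\psi^{-1}[2].
\end{equation}
Let $S$ be the fiber of the unit $\id\to\Cu\Cu^L$. Part (3) of the next lemma
is a case of the factorization of twists due to Halpern-Leistner and Shipman
\cite{HS}.

\begin{lemma}\label{lem:twist}
\begin{enumerate}
\item The functor $\Ca x^m\Cu$ is an extension of the functors of tensoring
with $q_*(x^m)\{-2\}[1]$ and with $q_*(x^m\omega_q)\psi\{-2\}$.
\item We have $S\Cu\cong\Cu\psi^{-1}[1]$.
\item We have $SxS\cong x\cN^{-1}$. The functor $S$ is invertible, and
$S^{-1}$ is the cone of the counit $\Cu\Cu^R\to\id$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the triangle $\id\to\iota^!\iota_*\to\cN[-1]$. Likewise,
the triangle $\cN^{-1}[1]\to\iota^*\iota_*\to\id$ shows that the counit
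$\Cu^L\Cu\to\id$ has fiber $\psi^{-1}[2]$. The composite
$\Cu\to\Cu\Cu^L\Cu\to\Cu$ is the identity, so (2) follows.

For (3), put $C_a=\iota_*x^aq^*$, and let $S_a$ be the fiber of
$\id\to C_aC_a^L$. Then $S_1=S$ and $S_0=x^{-1}Sx$. For an object $Z$, the
semiorthogonal decomposition of a $\PP^1$-bundle gives a functorial triangle
\[
q^*Z_0\to\iota^*Z\to xq^*Z_1,\qquad Z_0=q_*\iota^*Z,\quad Z_1=C_1^LZ.
\]
The unit $Z\to C_1Z_1$ factors through $\iota_*\iota^*Z$, so we get a triangle
$\cN^{-1}Z\to SZ\to C_0Z_0$. For any $Z'\in\cI(X')$ there is a map of
triangles of morphism complexes
\[
\begin{array}{ccccc}
\hom(xq^*Z_1,q^*Z')&\to&\hom(\iota^*Z,q^*Z')&\to&\hom(Z_0,Z')\\
\downarrow&&\downarrow&&\downarrow\\
\hom(C_1Z_1,C_0Z')&\to&\hom(Z,C_0Z')&\to&\hom(SZ,C_0Z').
\end{array}
\]
The middle arrow is an isomorphism by adjunction. The cone of the left arrow
is $\hom(x\cN^{-1}q^*Z_1[1],q^*Z')$, which vanishes because $x^{-1}\cN$ has
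degree $-1$ on the fibers of $q$. So the right arrow is an isomorphism, which
says that $SZ\to C_0Z_0$ is the unit for $C_0$. Hence $S_0S\cong\cN^{-1}$,
which is the stated formula. It shows that $S$ is invertible. The inverse is
the right adjoint of $S$, which is the cone of the counit.
\end{proof}

We will also use the following immediate consequence of the definition: an
equivalence that carries one cup functor to another conjugates the
corresponding functors $S$.

\section{Sheaves corresponding to link diagrams}\label{sec:sheaves}

\subsection{Link diagrams}

Write $Y=M\cup U_1\cup\cdots\cup U_k$, where $M$ is a circle bundle over
$\Sigma$ and $U_1,\dots,U_k$ are solid torus neighborhoods of the singular
fibers. We allow $k=0$. Fix an interior point $*\in\Sigma$. On
$\Sigma-\{*\}$ fix a section of $M$, and a foliation whose leaves near
$\partial\Sigma$ are circles parallel to the boundary.

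A generic link in $M$ projects to an immersed curve in $\Sigma-\{*\}$. Cutting
the fibers at the section turns each double point into a crossing. We mark by
an \emph{arrow} each point where the link meets the section. The resulting
diagram determines the link, which we frame by the fiber direction. By
\cite{DM,Mr,GM}, two diagrams give isotopic framed links in $M$ exactly when
they are related by the following moves:
\begin{enumerate}
\item[(a)] isotopy in $\Sigma-\{*\}$;
\item[(b)] the moves R2 and R3, and cancellation of curls of opposite sign;
\item[(c)] cancellation of opposite arrows, and passage of an arrow through a
crossing, which changes the crossing;
\item[(d)] passage of an edge across $*$, which adds a fixed number of arrows
to it.
\end{enumerate}

In a foliated chart we draw the leaves horizontally and read a diagram upward
as a word in cups, caps, crossings, and arrows. Let $\sigma_i$ be the crossing
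of strands $i$ and $i+1$ whose $A$-smoothing is the identity braid. The
orientation of $M$ converts the direction in which the link crosses the
section into a co-orientation of the arrow. Let $x_i$ be the arrow on strand
$i$ that is co-oriented to the right. We fix the sign of this convention so
that the second move in (c) reads $\sigma_ix_i\sigma_i=x_{i+1}$. Equivalently,
if the fiber is oriented so that $x_i$ moves a strand up, then the lower
strand of $\sigma_i$ goes from position $i$ to position $i+1$.

\subsection{A family of local systems}\label{ssec:family}

Choose a complete hyperbolic metric of finite area on the interior of
$\Sigma$, with holonomy
$\eta:\pi_1\Sigma\to PGL_2(\mathbb{R})\subset PSL_2(\C)$. Boundary curves have
parabolic holonomy. Every other essential simple closed curve has holonomy
whose eigenvalues have distinct absolute values. Every essential subsurface of
negative Euler characteristic has Zariski dense holonomy.

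Let $\ad$ be the local system with fiber $\fsl_2$ defined by $\eta$. Zariski
density and Poincar\'e duality give
\[
H^0(\Sigma;\ad)=H^2(\Sigma;\ad)=H^2(\Sigma,\partial\Sigma;\ad)=0.
\]
So there is a deformation $\eta_v$ over $\C[[v_1,\dots,v_d]]$ whose first
derivatives identify $\C^d$ with $H^1(\Sigma;\ad)$. Moreover
$H^1(\Sigma;\ad)$ surjects onto $H^1(\partial\Sigma;\ad)=\C^k$, on which the
derivatives of the boundary traces are coordinates. We may therefore choose
the coordinates $v$ so that the $i$-th boundary holonomy has a lift to $SL_2$
of trace $2+v_i$. Using a cyclic vector, we fix a conjugation of this lift to
$u_{v_i}$, where
\[
u_t=\begin{pmatrix}1&1\\t&1+t\end{pmatrix}.
\]

Let $\cT=z^{-1}\C[z^{-1}]$, regarded as a union of affine spaces, and let
$\cV$ be the formal completion of $\cT^d$ at the origin. A point of $\cV$ has
nilpotent coefficients, so it can be substituted for $v$. This gives an action
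of $\pi_1\Sigma$ on $\cV\times\Gr$ over $\cV$. It preserves the relation
$\sim$ and commutes with loop rotation.

\subsection{Spaces of colorings}\label{ssec:col}

Let $\Cr$ be the space of quadruples
$E_{\rm l}\sim E_{\rm t}\sim E_{\rm r}\sim E_{\rm b}\sim E_{\rm l}$ obtained
by gluing
\[
\Cr_1=\{E_{\rm t}=E_{\rm b}\},\qquad \Cr_2=\{E_{\rm l}=E_{\rm r}\}
\]
along their common divisor $\Fl$. The letters stand for left, top, right, and
bottom. The symmetries of the square act on $\Cr$.

Given a diagram $\Gamma$, choose a triangulation of $\Sigma$ containing
$\Gamma$ as a subcomplex. Assign to an open simplex the space $\Gr$, $\Fl$, or
$\Cr$, according as it lies in a region, lies in an edge, or is a crossing. In
each case the space records one lattice for each adjacent germ of a region, so
the space of a simplex projects to the space of any simplex having it as a
face. Twisting by $\eta_v$ gives a finite diagram of spaces over $\cV$. Its
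homotopy limit over $\cV$ is the \emph{space of colorings} $\Col(\Gamma)$.

This is the space of global sections of a constructible sheaf of spaces. It
therefore does not depend on the triangulation, and cutting $\Sigma$ along a
curve transverse to $\Gamma$ expresses it as a fiber product. Here colorings
of a subsurface or a curve are defined in the same way. We name three cases.

Inside a disk no twisting is needed, and we omit the factor $\cV$. A circle in
a disk that meets the diagram in $n$ points gives the space $\cP_n$ of chains
$E_0\sim\cdots\sim E_n$ with the derived condition $E_n=E_0$.

Near a boundary circle the twisting is pulled back along $v_i:\cV\to\cT$, so
we can work over $\cT$. A boundary circle with $n$ marked points gives
\[
\cM_n=\{(t,\,E_0\sim\cdots\sim E_n)\mid t\in\cT,\ E_n=u_tE_0\},
\]
again with a derived condition.

A layer containing one cup or cap gives the correspondence $D$ of Section
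\ref{ssec:cups}, between $\cP_{n-2}$ and $\cP_n$ or between $\cM_{n-2}$ and
$\cM_n$. We obtain functors $\Cu_i$, $\Ca_i$, and $S_i$ on these spaces.

\subsection{Construction of the sheaf}

Put $\Gamma$ in general position with respect to the foliation. Let
$\mathcal W_\Gamma$ be the product of the following line bundles on
$\Col(\Gamma)$.
\begin{enumerate}
\item An arrow co-oriented from a region colored $E$ to one colored $E'$
contributes $x(E,E')$.
\item A tangency with the foliation contributes $x(E,E')$, where $E$ colors
the inside of the cup or cap and $E'$ the outside.
\item A crossing $\sigma_i^{-1}$ contributes $\{-1\}$, and a crossing
$\sigma_i$ contributes
\[
x(E_{\rm t},E_{\rm r})\,x(E_{\rm b},E_{\rm l})\{-1\}
=\lambda_{\rm l}\lambda_{\rm r}\lambda_{\rm t}^{-1}\lambda_{\rm b}^{-1}\{-1\},
\]
where $\lambda_{\rm l}=\lambda(E_{\rm l})$, and so on.
\item The point $*$ contributes $\lambda(E_*)^{-N}$, where $E_*$ is the color
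at a fixed lift of $*$ to the universal cover.
\end{enumerate}
Rules (1)--(3) are invariant under the symmetries of a foliated chart. The
integer $N$ is defined as follows. Suppose a move (d) takes $*$ from a region
colored $E$ to one colored $E'$. It changes the signed number of arrows on the
edge by the obstruction to extending the section, and the signed number of
tangencies by twice the index of the foliation at $*$. So it multiplies the
contributions (1) and (2) by $x(E,E')^N$, for an integer $N$ that does not
depend on the diagram.

Let $\partial:\Col(\Gamma)\to\cM_0^k$ be restriction to the boundary. We
define
\[
[\Gamma]=\partial_*(\mathcal W_\Gamma\otimes\omega_{\Col(\Gamma)})
\in\cI(\cM_0^k).
\]
The same formula assigns an object of $\cI(\cP_n)$ to a tangle diagram in a
disk. By base change, $[\Gamma]$ depends on the part of $\Gamma$ inside a disk
only through that object, by way of a functor. Similarly, adding a layer to a
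disk or to a boundary collar applies the functor defined by the corresponding
correspondence and line bundle. For cups, caps, and arrows these functors are
$\Cu_i$, $\Ca_i$, and $x_i^{\pm1}$. We use the same letter for a layer and for
its functor.

\section{Invariance under Reidemeister moves}\label{sec:invar}

\begin{lemma}\label{lem:crossing}
The functors of the crossings $\sigma_i$ and $\sigma_i^{-1}$ are $S_i\{1\}$
and $S_i^{-1}\{-1\}$. In particular there is an exact triangle
\begin{equation}\label{eq:skein}
\Cu_i\Ca_i\{-1\}\to\sigma_i\to\id\{1\}.
\end{equation}
\end{lemma}

\begin{proof}
As correspondences, $\Cr_1$ is the identity and $\Cr_2$ is the fiber product
of the $\PP^1$-bundle $q$ with itself. They meet in the diagonal $D$ of
$\Cr_2$. The sheaf $\omega_{\Cr}$ is the pushout of
$\omega_{\Cr_1}\leftarrow\omega_D\to\omega_{\Cr_2}$, so it is the cone of the
composite
\[
\omega_{\Cr_2}(D)[-1]\to\omega_D\to\omega_{\Cr_1}.
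\]
Here $\cO(D)=x(E_{\rm l},E_{\rm t})^{-1}x(E_{\rm l},E_{\rm b})^{-1}\{2\}$. The
first map is restriction to the diagonal and the second is the trace map. They
are the maps of kernels that induce the counits
\[
\Cu_i\Cu_i^R=\iota_*x_iq^*q_*x_i^{-1}\iota^!\to\iota_*\iota^!\to\id .
\]
By Lemma \ref{lem:twist}(3), the kernel $\omega_{\Cr}$ gives $S_i^{-1}$. This
proves the claim for $\sigma_i^{-1}$. By definition, the other crossing gives
$x_{i+1}S_i^{-1}x_i^{-1}\{-1\}$. This is $S_i\{1\}$, because
$S_ix_iS_i\cong x_{i+1}\{-2\}$. The triangle follows from \eqref{eq:adj}.
\end{proof}

\begin{theorem}\label{thm:invar}
The isomorphism class of $[\Gamma]$ depends only on the framed link in $M$
represented by $\Gamma$.
\end{theorem}

\begin{proof}
Moves (a), (c), and (d) do not change $\Col(\Gamma)$, so for them we only need
to compare line bundles. Under an isotopy, tangencies appear in pairs whose
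contributions cancel, and a tangency can pass through a crossing. In the
latter case, up to symmetry, the contribution of the tangency changes from
$\lambda_{\rm b}\lambda_{\rm r}^{-1}$ to
$\lambda_{\rm l}\lambda_{\rm t}^{-1}$. At the same time the leaf through the
crossing moves to the other pair of opposite regions. For either kind of
crossing, this multiplies its contribution by
$\lambda_{\rm t}\lambda_{\rm b}\lambda_{\rm l}^{-1}\lambda_{\rm r}^{-1}$. The
two changes cancel. Invariance under (c) and (d) follows from \eqref{eq:det}
and the definitions.

For the moves (b) we compare functors on the categories $\cI(\cP_n)$. Move R2
holds by Lemma \ref{lem:crossing}. By Lemma \ref{lem:twist}(2) we have
$\sigma_i\Cu_i\cong\Cu_i\{-3\}[1]$, so curls of opposite sign give inverse
shifts. Isotopy and R2 give $\sigma_{i+1}\sigma_i\Cu_{i+1}\cong\Cu_i$. So the
equivalence $\sigma_{i+1}\sigma_i$ conjugates $S_{i+1}$ to $S_i$, which is
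move R3.
\end{proof}

\section{Filling a singular fiber}\label{sec:fill}

\subsection{The handle slide}\label{ssec:slide}

Fix a boundary torus of $M$, and consider two strands in its collar. Put
$\sigma=\sigma_1$ and $x=x_1$. Let $\rho$ be the layer in which the first
strand goes around the boundary circle and becomes the second. Its functor on
$\cI(\cM_2)$ is pushforward along $(E_0,E_1)\mapsto(E_1,u_tE_0)$. We have
\begin{equation}\label{eq:rels}
\sigma x_1\sigma=x_2,\qquad \rho x_1=x_2\rho,\qquad \rho x_2=x_1\rho,\qquad
\rho^2\Cu=\Cu=x_1x_2\Cu ,
\end{equation}
both as framed tangles and, up to isomorphism, as functors. In both settings
the subgroup $C$ generated by $\rho^2$ and $x_1x_2$ is central in the group
generated by $\sigma$, $x$, and $\rho$. Put
\[
\xi=\sigma^{-1}\rho,\qquad \varpi=x\sigma .
\]
Writing $\equiv$ for equality modulo $C$, we get from \eqref{eq:rels}
\begin{equation}\label{eq:invol}
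\varpi^2\equiv(\varpi\xi)^2\equiv(\sigma\xi)^2\equiv1.
\end{equation}

Identify the torus with $\mathbb{R}^2/\Z^2$, with the section horizontal and
the fiber vertical. The meridian of the solid torus $U$ attached to it has
class $(p,-s)$, where $p\ge2$ is the multiplicity of the singular fiber and
$\gcd(p,s)=1$. We choose the section so that $s\ge1$. For $0<r<s$ define
\[
\nu_r=rp/s,\qquad a_r=\lfloor\nu_r\rfloor,\qquad
W_r=\xi^{a_r}\sigma^{-1}\varpi\,\xi^{-a_r}.
\]
Put $\beta_0=1$, and define
\[
\beta_r=W_r\cdots W_1,\qquad J=\varpi\xi^{-p},\qquad \pi=J\beta_{s-1}.
\]
Since $a_{s-r}=p-1-a_r$, relations \eqref{eq:invol} give $J^2\equiv1$ and
\begin{equation}\label{eq:sym}
JW_rJ\equiv W_{s-r}^{-1},\qquad \beta_{s-1-r}\pi\equiv J\beta_r,\qquad
\pi^2\equiv1.
\end{equation}

\begin{lemma}\label{lem:slide}
Two framed links in $M$ are isotopic in $Y$ exactly when they are related by
isotopies in $M$ and by replacing a final cap $\Ca$ in a boundary collar with
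$\Ca\pi$, or the reverse.
\end{lemma}

\begin{proof}
A generic isotopy crosses the singular fibers finitely many times. At each
crossing, a short arc of a meridian of $U$ is replaced with the complementary
arc. We check that $\Ca\pi$ is that complementary arc.

Modulo $C$, a braid is determined by the path in $\mathbb{R}^2-\Z^2$ traced by
the difference of its two points. This path starts at $(-\epsilon,0)$. The
braid $x$ translates by $(0,1)$, the braid $\rho$ goes straight to
$(-1+\epsilon,0)$, and $\sigma$ is a half turn through $(0,-\epsilon)$. Move
the starting point along this half turn to $(0,-\epsilon)$. Then $\xi$
translates by $(-1,0)$, and $\varpi$ goes straight to $(0,-1+\epsilon)$. The
braid $\sigma^{-1}\varpi$ continues to $(0,-1-\epsilon)$, passing to the right
of $(0,-1)$. So the path of $\pi$ crosses height $-r$ between $a_r$ and
$a_r+1$, and ends next to $(p,-s)$. It is homotopic to the straight segment,
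as required.

It remains to check framings. In $U$, the arc $\Ca\pi$ is isotopic to $\Ca$
with some number $m$ of half twists, so $\Ca\pi^2$ is isotopic to $\Ca$ with
$2m$ half twists. Since $\pi^2\in C$, we have $m=0$.
\end{proof}

Let $\delta\in\cI(\cM_0)$ be the skyscraper sheaf at the point $(0,E^0)$. The
rest of this section is devoted to the following result.

\begin{theorem}\label{thm:fill}
There is a functor $\Phi:\cI(\cM_0)\to\cI(\pt)$ such that:
\begin{enumerate}
\item $\Phi\Ca\pi\cong\Phi\Ca$;
\item $\Phi(\delta)\cong\C$;
\item $\Phi(Z)$ has finite-dimensional cohomology whenever $Z$ is obtained
from $\delta$ by applying finitely many functors $\Ca\gamma\Cu$, where each
$\gamma$ is a word in $\sigma^{\pm1}$, $x^{\pm1}$, and $\rho^{\pm1}$.
\end{enumerate}
\end{theorem}

\subsection{A second grading}

We first degenerate $\cM_0$ and $\cM_2$. The pairs $(\tau,y)$, where
$\tau\in\C$ and $y$ is a $2\times2$ matrix with
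\begin{equation}\label{eq:group}
\tr y+\tau\det y=0,
\end{equation}
form a smooth group scheme over the $\tau$-line, with product $y+y'+\tau yy'$.
Put $u=1+\tau y$. This identifies the fiber with $SL_2$ for $\tau\ne0$, and
the fiber at $\tau=0$ is $\fsl_2$. If $y^*$ is the adjugate of $y$, then
$u^{-1}y=yu^{-1}=-y^*$. Let $\mathcal G$ be the loop group, in which $y$ has
entries in $\cK$. Define ind-schemes over $\mathcal G$ by
\[
\cQ_0=\{(\tau,y,E_0)\mid yE_0\subset E_0\},\qquad
\cQ_2=\{(\tau,y,E_0\sim E_1)\mid z^{1/2}yE_0\subset E_1\}.
\]
For fixed lattices, equation \eqref{eq:group} takes values in $\cO$ and in
$z^{-1}\cO$ respectively, and its derivative $y'\mapsto\tr(u^{-1}y')$ is
surjective. So both are flat over the $\tau$-line.

On $\cQ_2$ put $E_2=uE_0$, so that $E_1\sim E_2$. Taking adjugates gives
$z^{1/2}y^*E_1\subset E_0$, which has two consequences. First,
$(E_0,E_1)\mapsto(E_1,E_2)$ is an automorphism $\rho$ of $\cQ_2$ over
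$\mathcal G$. Second, $yu^{-1}$ induces a map of line bundles
\begin{equation}\label{eq:section2}
E_2/z^{1/2}E_1\to z^{-1/2}E_1/E_0,
\end{equation}
whose product with $\tau$ is the map \eqref{eq:section}. Its zero divisor is
$D=\{yE_0\subset E_0\}$, which is a $\PP^1$-bundle over $\cQ_0$. The
automorphism $\rho^2$ is the action of $u$, so it preserves $D$ and covers the
identity of $\cQ_0$.

For $n=0,2$ let $\tM_n$ be the derived pullback of $\cQ_n$ along
\[
\mathbb A^1\times\cT\to\mathcal G,\qquad
(\tau,t)\mapsto y_t=\begin{pmatrix}0&1\\t&\tau t\end{pmatrix}.
\]
This is also the fiber product of $\cQ_n$ and
$\Gr\times\mathbb A^1\times\cT$ over $\Gr\times\mathcal G$. We may divide
$\cQ_n$ and $\Gr\times\mathcal G$ on the right by the subgroup of elements of
$\mathcal G$ lying in $\End(E_0)$. The quotients are of ind-finite type, so
$\tM_n$ is a space. Its fiber at $\tau=1$ is $\cM_n$.

These spaces carry an action of $(\C^*)^2$, whose weights we write as $(w,j)$.
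If $e_1,e_2$ is the standard basis, we give $z^{-k}e_1$ weight $(4k,4k+2)$ and
$z^{-k}e_2$ weight $(4k,4k-2)$. From now on $\{1\}$ raises weights by $(1,1)$,
and $\sh1$ raises them by $(0,1)$. We let $y$ range over $\End(\cK^2)\sh{-4}$.
All the maps above are then equivariant, provided that the function $\tau$ and
the coefficient $t_k$ of $z^{-k}$ in $t$ have weights
\begin{equation}\label{eq:weights}
\tau:\ (0,-4),\qquad t_k:\ (-4k,\,8-4k).
\end{equation}

Until the end of Section \ref{ssec:leading} we work with
$(\C^*)^2$-equivariant sheaves on $\tM_0$ and $\tM_2$. Their morphism
complexes are bigraded $\C[\tau]$-modules. By adjunction, the derived quotient
$\Hom(Z,Z')/(\tau-a)$ is the morphism complex of the restrictions to the fiber
$\tau=a$. Section \ref{ssec:cups} applies with
\[
\cN=x_1x_2^{-1}\{2\}\sh{-4},\qquad \psi=\{4\}\sh{-4}.
\]
The important point is that $\psi$ has $j$-weight zero. Put
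$\sigma=S\{1\}\sh{-2}$. Then \eqref{eq:rels} holds, by Lemma
\ref{lem:twist}(3) and the description of $\rho^2$. Hence $C$ is central, and
\eqref{eq:invol} and \eqref{eq:sym} hold. At $\tau=1$ we recover the earlier
functors. At $\tau=0$ we have $u=1$, so $C$ acts trivially.

\subsection{The objects $P_n$}

Let $E^1$ be the lattice spanned by $z^{1/2}e_1$ and $z^{-1/2}e_2$. The
conditions $(E_0,E_1)=(E^0,E^1)$ and $t=t_1z^{-1}$ define a closed plane in
$\tM_2$, with coordinates $\tau$ and $t_1$. Let $F$ denote this plane and also
its structure sheaf.

On $F$ the section \eqref{eq:section2} is a unit times $t_1$. So $\Ca F$
restricts at $\tau=1$ to a shift of $\delta$. On the other hand, $y_t$ never
preserves $E^1$, so $\rho F$ is disjoint from $D$. Define
\[
P_0=\rho F,\qquad P_n=\xi^nP_0,\qquad Q_n=P_n\sh{-n}.
\]
Then $\Ca P_0=0$ and $SP_0\cong P_0$. Equivariant line bundles on $F$ are
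characters, and evaluation at the origin gives $x_2|_F=\{-1\}\sh2$. Therefore
$\varpi P_0\cong P_0$, with no shift. Up to the action of $C$, it follows that
\begin{equation}\label{eq:reflect}
\varpi P_n\cong P_{-n},\qquad JP_n\cong P_{p-n}.
\end{equation}

We say that an object \emph{has terms} $Z_1,\dots,Z_m$ if it is an iterated
extension of these objects in some order. Each term is taken up to
cohomological shift, shift of the weight $w$ alone, and the action of $C$.
Thus we keep track of shifts in $j$ only. By \eqref{eq:adj} and Lemma
\ref{lem:twist}(3), for every $Z$,
\begin{equation}\label{eq:quad}
S^{\pm1}Z\ \text{ has terms }\ S^{\mp1}Z,\ Z,\ Z.
\end{equation}

\begin{lemma}\label{lem:terms}
In the following statements, $m$ and $n$ have the same parity.
\begin{enumerate}
\item For $n\ge0$, the object $S^{\pm1}Q_{\pm n}$ has one term $Q_{\mp n}$,
and its other terms are $Q_m$ with $|m|<n$.
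\item For every $n$, the object $W_rP_n$ has terms $P_m\sh{2a_r+1-n-m}$.
Exactly one has $m=n$. The others satisfy $|m-\nu|<|n-\nu|$ for all
$\nu\in(a_r,a_r+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell=\xi\sh{-1}$, so that $\ell Q_n=Q_{n+1}$. By \eqref{eq:invol}, we
have $S\ell\equiv\ell^{-1}S^{-1}$ up to a shift of $w$. Up to the ambiguities
allowed for terms, this gives
\[
SQ_n=\ell^{-1}S^{-1}Q_{n-1},\qquad S^{-1}Q_{-n}=\ell SQ_{1-n}.
\]
Part (1) for $n=0,1$ follows from $SQ_0\cong Q_0$, and the general case
follows by induction using \eqref{eq:quad}.

For (2), conjugation by $\xi$ reduces us to $a_r=0$. By \eqref{eq:reflect},
the object in question is then $S^{-1}Q_{-n}\sh{1-n}$. For $n\ge0$, part (1)
gives one term $Q_n\sh{1-n}$ and terms $Q_m\sh{1-n}$ with $|m|\le n-2$. For
$n<0$, apply part (1) to $\ell SQ_{1-n}$. This gives one term $Q_n\sh{1-n}$
and terms $Q_m\sh{1-n}$ with $n+2\le m\le-n$. The stated inequality holds in
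both cases.
\end{proof}

\begin{lemma}\label{lem:local}
The cohomology of $\End(F)/\tau$ lies in weights $j\ge0$, and its part of
weight $j=0$ is spanned by the identity. For any coherent complex $Z$, the
weight $j$ is bounded below on the cohomology of $\Hom(F,Z)/\tau$.
\end{lemma}

\begin{proof}
We work on the fiber $\tau=0$, where $F$ is the $t_1$-line. Let
$\mathsf e,\mathsf h,\mathsf f$ be the standard basis of $\fsl_2$. This fiber
is the derived locus in $\cT\times\Fl$ where $y_t=\mathsf e+t\mathsf f$ lies
in $\fsl(E_0)+\fsl(E_1)$. At a point of $F$ its tangent complex is
\[
\cT\oplus\fsl_2(\cK)/\mathfrak i\longrightarrow\fsl_2(\cK)/\mathfrak p,\qquad
(t',g)\mapsto t'\mathsf f+[y_t,g],
\]
where
\[
\mathfrak i=z\cO y_t\oplus\cO\mathsf h\oplus\cO\mathsf f,\qquad
\mathfrak p=\cO\mathsf e\oplus\cO\mathsf h\oplus z^{-1}\cO\mathsf f .
\]
Modulo $\cK\mathsf f$ we have $[y_t,\mathsf h]=-2\mathsf e$ and
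$[y_t,\mathsf f]=\mathsf h$. So this map is surjective, with kernel
$\C z^{-1}\oplus(\cK/z\cO)y_t$. Let $V=\C[z^{-1}]\sh4$, and let $\widehat V$
be its formal completion at zero. It follows that the equivariant map
\[
(t_1,a)\mapsto\bigl(t_1z^{-1},\ \exp(ay_t)E^0,\ \exp(ay_t)E^1\bigr)
\]
identifies $F\times\widehat V$ with the formal neighborhood of $F$. Hence
$\Hom(F,Z)/\tau$ is computed by a Koszul complex
$R\Gamma_F(Z)\otimes\wedge^\bullet V$, where $R\Gamma_F$ is local cohomology.
All weights of $V$ have $j>0$, and so does $t_1$. Taking $Z=F$ gives the first
statement.

For the second we must bound $R\Gamma_F(Z)$, which we may do after pushing
forward to $\cT\times\Fl$. An open neighborhood of $(E^0,E^1)$ in $\Fl$ is the
free orbit of the group of elements of $SL_2(\C[z^{-1}])$ that are upper
unipotent at $z=\infty$. The matrix coefficients of this group have $j\le0$.
So do the $t_k$ with $k\ge2$, by \eqref{eq:weights}. Thus near $F$ we may
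regard $Z$ as a coherent complex on $F\times\mathbb A^m$, where the
coordinates on $\mathbb A^m$ have $j\le0$. It has a finite equivariant free
resolution. The local cohomology of the structure sheaf is spanned by
monomials in $t_1$ and in the inverses of these coordinates, so it has
$j\ge0$. The bound follows.
\end{proof}

\begin{lemma}\label{lem:cone}
The cohomology of $\Hom(P_m,P_n)/\tau$ lies in weights $j\ge|n-m|$.
\end{lemma}

\begin{proof}
Put $H_n=\Hom(P_0,P_n)/\tau$. Applying $\xi$ and $\varpi$ gives
$\Hom(P_m,P_n)/\tau\cong H_{n-m}\cong H_{m-n}$. We show by induction on
$n\ge0$ that $H_n$ lies in weights $j\ge n$. The case $n=0$ is Lemma
\ref{lem:local}. Let $n>0$. Since $SP_0\cong P_0$, we have
$H_n\sh{-n}\cong\Hom(P_0,SQ_n)/\tau$. By Lemma \ref{lem:terms}(1), this
complex has one term $H_n\sh n$, and other terms $H_m\sh{-m}$ with $|m|<n$.
The latter lie in weights $j\ge0$ by induction. If $H_n\neq0$, it has a lowest
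weight $j_0$ by Lemma \ref{lem:local}. If $j_0<n$, then $H_n\sh{-n}$ is
nonzero in the negative weight $j_0-n$, while all its terms vanish in that
weight. This is a contradiction.
\end{proof}

\subsection{Leading terms}\label{ssec:leading}

For $0\le r<s$ put $\theta_r=(r+\frac12)p/s$, and define
\[
\phi_r(P_n\sh j)=j-\frac sp(n-\theta_r)^2+b_r,
\]
where $b_0=0$ and $b_r-b_{r-1}=2\nu_r-2a_r-1$. These increments change sign
under $r\mapsto s-r$, so $b_{s-1-r}=b_r$. We say that an object has
\emph{$r$-leading term} $(n,d)$ if it has one term $P_n\sh j$ with $\phi_r=d$,
and all its other terms are objects $P_m\sh{j'}$ with $\phi_r>d$.

For $0\le n\le p$, let $r(n)$ be the number of indices $r$ with $a_r<n$. Then
$|n-\theta_{r(n)}|\le p/2s$ and $r(p-n)=s-1-r(n)$. Define
\[
\Delta_n=\beta_{r(n)}^{-1}P_n,\qquad d_n=\phi_{r(n)}(P_n).
\]
We have $d_{p-n}=d_n$. By \eqref{eq:sym} and \eqref{eq:reflect}, we have
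$\pi\Delta_n\cong\Delta_{p-n}$ up to the action of $C$, with no shift. Put
$S'=\pi S\pi^{-1}$.

\begin{lemma}\label{lem:leading}
The object $\Delta_n$ has $0$-leading term $(n,d_n)$. If $Z$ is any object
with $0$-leading term $(n,d)$, then:
\begin{enumerate}
\item if $n\ge0$, then $SZ$ has $0$-leading term $(-n,d)$;
\item if $n\le p$, then $S'Z$ has $0$-leading term $(2p-n,d)$;
\item for $0\le l\le p$, the cohomology of $\Hom(\Delta_l,Z)/\tau$ lies in
weights $j\ge d-d_l$, and the inequality is strict if $n\ne l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\theta_r=\nu_r+p/2s$ and $\theta_{r-1}=\nu_r-p/2s$, expanding the
squares gives
\[
\phi_r(P_m\sh{2a_r+1-n-m})-\phi_{r-1}(P_n)
=\frac sp\bigl((n-\nu_r)^2-(m-\nu_r)^2\bigr).
\]
By Lemma \ref{lem:terms}(2), the functor $W_r$ therefore turns an
$(r-1)$-leading term into the same $r$-leading term. The functor $J$ turns an
$r$-leading term $(n,d)$ into an $(s-1-r)$-leading term $(p-n,d)$. By
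\eqref{eq:sym}, it follows that $W_r^{-1}$ turns an $r$-leading term into the
same $(r-1)$-leading term. This proves the first statement. It also shows that
$\pi^{\pm1}$ acts on $0$-leading terms by $(n,d)\mapsto(p-n,d)$.

We have $\phi_0(Q_m)=-sm^2/p-p/4s$. By Lemma \ref{lem:terms}(1) and
\eqref{eq:quad}, for every $m$ the terms $Q_{m'}$ of $SQ_m$ satisfy
$|m'|\le|m|$. So $S$ never lowers $\phi_0$, and (1) follows from Lemma
\ref{lem:terms}(1). Conjugating by $\pi$ gives (2).

For (3), put $r=r(l)$ and apply $\beta_r$. We must estimate
$\Hom(P_l,P_m\sh j)/\tau$ for each term $P_m\sh j$ of $\beta_rZ$. Let $\phi$
be the value of $\phi_r$ on this term. By Lemma \ref{lem:cone}, the weights
are at least
\[
j+|m-l|=\phi-d_l+\frac sp(m-l)^2+\frac{2s}p(m-l)(l-\theta_r)+|m-l|
\ \ge\ \phi-d_l+\frac sp(m-l)^2 .
\]
This is at least $d-d_l$. Equality is possible only for the leading term, and
only if $n=l$.
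\end{proof}

\subsection{Construction of the functor}

The following definitions make sense both over the $\tau$-line and at
$\tau=1$. Put $\Cu'=\pi\Cu$. Let $\cD$ be the homotopy fiber product of the
functors $\Cu$ and $\Cu'$. Its objects are triples $(a,Z,a')$ with
isomorphisms $Z\to\Cu a$ and $Z\to\Cu'a'$. The projections to $a$ and to $Z$
preserve limits and colimits. Let $I_0$ and $I$ be their left adjoints, so
that $I\cong I_0\Cu^L$. The functor $I$ preserves compact objects, and it is
unchanged by the action of $C$.

The next lemma is analogous to the word length filtration of an amalgamated
free product \cite{Wa}.

\begin{lemma}\label{lem:words}
The middle component of $I(Z)$ is the colimit of a sequence that starts with
$Z$. Its successive cones are finite extensions of shifts of the objects $TZ$,
where $T$ runs once through the nonempty alternating words in $S$ and $S'$.
The functor $I$ commutes with restriction to $\tau=1$.
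\end{lemma}

\begin{proof}
Consider triples $(a,Z,a')$ with arbitrary maps $Z\to\Cu a$ and $Z\to\Cu'a'$,
and let $c$ and $c'$ be the cones of these maps. The complex of morphisms from
such a triple to an object $(b,Z_1,b')$ of $\cD$ is
\begin{equation}\label{eq:fiber}
\hom(a,b)\times_{\hom(Z,Z_1)}\hom(a',b').
\end{equation}
Replace the triple with $(a,\Cu a,a'')$, where $a''$ is the pushout of
$a'\leftarrow(\Cu')^LZ\to(\Cu')^L\Cu a$. This does not change
\eqref{eq:fiber}. The cone of the map from the old triple to the new one is
$(0,c,(\Cu')^Lc)$, whose second structure map is the unit. So the middle
component is extended by $c$, the new $c$ is zero, and the new $c'$ is an
extension of the old $c'$ and $S'c[1]$. There is a symmetric operation that
makes $c'$ zero.

Start with $(\Cu^LZ,Z,(\Cu')^LZ)$. For this triple \eqref{eq:fiber} is
$\hom(Z,Z_1)$, and $c=SZ[1]$, $c'=S'Z[1]$. Apply the two operations
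alternately and take the colimit. The cones $c$ and $c'$ of the colimit both
vanish, since each vanishes along a cofinal sequence. So the colimit lies in
$\cD$, and it is $I(Z)$. The middle component is extended first by $SZ$, then
by $S'Z$ and $S'SZ$, then by $SS'Z$ and $SS'SZ$, and so on, up to shifts.
Every step commutes with restriction to $\tau=1$, by base change.
\end{proof}

Let $G=\bigoplus_{0<n<p}I(\Delta_n)$. Let $\widetilde B$ be its dg
endomorphism algebra over the $\tau$-line, and let $B$ be its dg endomorphism
algebra at $\tau=1$. By Lemma \ref{lem:words}, we have
$B=\widetilde B/(\tau-1)$.

Since $\pi^2\Cu\cong\Cu$, the rule $\varsigma(a,Z,a')=(a',\pi Z,a)$ defines an
autoequivalence of $\cD$, and $\varsigma I\cong I\pi$. It carries
$I(\Delta_n)$ to $I(\Delta_{p-n})$, so it induces automorphisms of
$\widetilde B$ and $B$.

\begin{lemma}\label{lem:aug}
There is a homomorphism $B\to\C^{p-1}$ in the homotopy category of
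weight-graded dg algebras that takes the projections onto the summands of $G$
to the standard idempotents. It intertwines $\varsigma$ with a permutation of
the factors.
\end{lemma}

\begin{proof}
Assign \emph{degree} $j-d_n+d_l$ to a morphism $I(\Delta_l)\to I(\Delta_n)$ of
weight $j$. This is an algebra grading on $\widetilde B$. It is preserved by
$\varsigma$, and $\tau$ has degree $-4$.

By Lemma \ref{lem:words}, the complex $\Hom(I\Delta_l,I\Delta_n)$ has an
exhaustive filtration whose quotients are $\Hom(\Delta_l,\Delta_n)$ and
cohomological shifts of the complexes $\Hom(\Delta_l,T\Delta_n)$. By Lemma
\ref{lem:leading}, the object $T\Delta_n$ has $0$-leading term $(n',d_n)$,
where $n'$ belongs to one of the sequences
\[
-n,\ 2p+n,\ -2p-n,\ \dots\qquad\text{and}\qquad 2p-n,\ n-2p,\ 4p-n,\ \dots.
\]
None of these integers lies in $[0,p]$. So Lemmas \ref{lem:leading}(3) and
\ref{lem:local} show that $\widetilde B/\tau$ is acyclic in negative degrees,
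and that its degree zero part is quasi-isomorphic to the algebra $\C^{p-1}$
spanned by the projections.

Choose $\mu>0$ such that $4$ and all the $d_n$ lie in $\mu\Z$. Adjoin to
$\C[\tau]$ an element $\upsilon$ of degree $-\mu$ with
$\upsilon^{4/\mu}=\tau$, and put
$B'=\widetilde B\otimes_{\C[\tau]}\C[\upsilon]$. Then
$B'/\upsilon=\widetilde B/\tau$ and $B'/(\upsilon-1)=B$. The latter is the
homotopy colimit of
\[
B'_0\xrightarrow{\ \upsilon\ }B'_{-\mu}\xrightarrow{\ \upsilon\ }
B'_{-2\mu}\xrightarrow{\ \upsilon\ }\cdots,
\]
where subscripts denote degrees. The cones of these maps are the negative
degree parts of $\widetilde B/\tau$, which are acyclic. So $B'_0\to B$ is a
quasi-isomorphism of algebras, and we obtain
\[
B\xleftarrow{\ \simeq\ }B'_0\longrightarrow(\widetilde B/\tau)_0\simeq\C^{p-1}.
\]
This construction preserves the weight $w$, and it is natural in the graded
$\C[\tau]$-algebra $\widetilde B$. Naturality gives the last statement.
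\end{proof}

From now on we work at $\tau=1$. Define
\[
\Phi(a)=\Hom(G,I_0a)\otimes^L_B\C^{p-1}.
\]

\begin{proof}[Proof of Theorem \ref{thm:fill}]
By Lemma \ref{lem:aug}, the functor $\Hom(G,-)\otimes^L_B\C^{p-1}$ is
unchanged by composition with $\varsigma$. Since
$I_0\Cu^L\pi\cong\varsigma I_0\Cu^L$, and $\Ca$ is a shift of $\Cu^L$, this
proves (1).

By construction $\Phi\Ca\Delta_n$ is one-dimensional for $0<n<p$. It vanishes
for $n=0$ because $\Ca P_0=0$, and for $n=p$ by (1). By Lemma
\ref{lem:terms}(2), each $W_r$ with $a_r=0$ fixes $P_1$ up to a shift and the
action of $C$. Up to these ambiguities, then, $\Delta_1$ is
$P_1=\sigma^{-1}\rho^2F$. Taking adjoints in Lemma \ref{lem:twist}(2) shows
that $\Ca\sigma^{\pm1}$ is a shift of $\Ca$. So $\Ca\Delta_1$ is a shift of
$\delta$. After replacing $\Phi$ with a shift, we obtain (2).

For (3), let $\cF$ be the category of objects $Z$ such that $\Phi\Ca Z$ has
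finite-dimensional cohomology. It is triangulated, it is stable under shifts,
$C$, $\sigma^{\pm1}$, and $\pi^{\pm1}$, and it contains
$\Delta_0,\dots,\Delta_p$. Let $\cJ(n,m)$ be the category of objects whose
terms are shifts of $P_{n-m},P_{n-m+2},\dots,P_{n+m}$. By Lemma
\ref{lem:terms}(2) and \eqref{eq:sym}, the functors $W_r^{\pm1}$ preserve
$\cJ(a_r,m)$ and $\cJ(a_r+1,m)$. We claim that
\[
\beta_{r(n)}^{-1}\cJ(n,m)\subset\cF\qquad(0\le n\le p,\ m\ge0).
\]
This holds for $m=0$. Let $m>0$, and assume it for $m-1$. If $n'=n\pm1$ lies
in $[0,p]$, then $\beta_{r(n)}$ and $\beta_{r(n')}$ differ by factors $W_r$
with $\{a_r,a_r+1\}=\{n,n'\}$. Hence
\[
\beta_{r(n)}^{-1}\cJ(n',m-1)=\beta_{r(n')}^{-1}\cJ(n',m-1)\subset\cF.
\]
For $0<n<p$, the two categories $\cJ(n\pm1,m-1)$ generate $\cJ(n,m)$, and the
claim follows. For $n=0$ we obtain $P_{2-m},P_{4-m},\dots,P_m\in\cF$. Then
$SP_m\in\cF$, and Lemma \ref{lem:terms}(1) gives $P_{-m}\in\cF$. The case
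$n=p$ follows from the case $n=0$ by applying $\pi$.

So $\cF$ contains every object whose terms are shifts of the $P_n$. By Lemma
\ref{lem:terms}, \eqref{eq:reflect}, and \eqref{eq:quad}, the category of such
objects is stable under $\sigma$, $\xi$, $\varpi$, and their inverses. It is
therefore stable under $x^{\pm1}$ and $\rho^{\pm1}$, and also under $\Cu\Ca$
by \eqref{eq:skein}. It contains $F$, and $\Ca F$ is a shift of $\delta$. This
proves (3).
\end{proof}

\section{Links in Seifert fibered spaces}\label{sec:links}

Let $\Phi_1,\dots,\Phi_k$ be the functors of Theorem \ref{thm:fill} for the
singular fibers of $Y$. Given a framed link $L$ in $Y$, isotope it into $M$
and choose a diagram $\Gamma$. We define
\[
\Kh(Y,L)=H^*\bigl((\Phi_1\otimes\cdots\otimes\Phi_k)[\Gamma]\bigr),
\]
bigraded by cohomological degree and weight. For $k=0$ this is simply the
cohomology of $[\Gamma]\in\cI(\pt)$.

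\subsection{Essential multicurves}

The following lemma is the reason for the choices in Section
\ref{ssec:family}.

\begin{lemma}\label{lem:rigid}
Suppose that $\Gamma$ has no crossings, and that no component bounds a disk or
is parallel to the boundary. Then $\Col(\Gamma)$ is a finite reduced set, and
$[\Gamma]$ is a direct sum of weight shifts of $\delta^{\boxtimes k}$, one for
each coloring. In particular $[\emptyset]=\delta^{\boxtimes k}$.
\end{lemma}

\begin{proof}
Call a region \emph{thick} if it has negative Euler characteristic. There is
at least one thick region, and every region meeting $\partial\Sigma$ is thick.
The other regions are annuli and M\"obius bands.

At a $\C$-point of $\Col(\Gamma)$ we have $v=0$, and the color of each region
is fixed by its holonomy. A subgroup of $PSL_2(\C)$ fixing a lattice
$E\ne E^0$ fixes the first edge of the path from $E^0$ to $E$ in the tree, and
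so fixes a line in $\C^2$. Thus every thick region has color $E^0$. The
holonomy of any other region has eigenvectors $f_1,f_2$, and it fixes only the
lattices $z^{m/2}\cO f_1\oplus z^{-m/2}\cO f_2$ with $m\in\Z$. Since $\Sigma$
is connected, $m$ is bounded. So there are finitely many $\C$-points.

We now compute the tangent complex at one of them. Let $\Theta$ be the
constructible sheaf on $\Sigma$ formed by the tangent spaces to $\Gr$ and
$\Fl$ at the given colors. The tangent complex relative to $\cV$ is
$C^*(\Sigma;\Theta)$. Put $\ad^-=\ad\otimes z^{-1}\C[z^{-1}]$. The tangent
space of $\cV$ is
\[
H^1(\Sigma;\ad^-)\simeq C^*(\Sigma;\ad^-)[1],
\]
and its connecting map to $C^*(\Sigma;\Theta)[1]$ is induced by the
infinitesimal action $\ad^-\to\Theta$. So the tangent complex of
$\Col(\Gamma)$ is $C^*(\Sigma;\Theta')$, where $\Theta'$ is the cone of
$\ad^-\to\Theta$.

On a thick region $\Theta'=0$. Every other stratum is a circle, an annulus, or
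a M\"obius band. On it we decompose $\Theta'$ under the torus with
eigenvectors $f_1,f_2$. The Cartan part is the cone of
$z^{-1}\C[z^{-1}]\to\cK/\cO$, which is zero. On the two root parts the
monodromy is a scalar of absolute value different from one, so they have no
compactly supported cohomology. Hence $C^*(\Sigma;\Theta')=0$, and
$\Col(\Gamma)$ is a finite reduced set. Each of its points maps to $(0,E^0)$
in each factor $\cM_0$, which gives the description of $[\Gamma]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection*{Invariance}
By Theorem \ref{thm:invar} and Lemma \ref{lem:slide}, we only need to compare
two diagrams that end in $\Ca$ and in $\Ca\pi$ in one boundary collar. Their
sheaves are obtained from a single object of
$\cI(\cM_2)\otimes_{\cI(\pt)}\cI(\cM_0^{k-1})$ by applying $\Ca$ and $\Ca\pi$
to the first factor. By Theorem \ref{thm:fill}(1) they have the same homology.

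\subsubsection*{Skein relations}
A ball in $Y$ can be isotoped to a standard small ball in $M$ that is disjoint
from the section. The triangle \eqref{eq:skein} then gives property (2). By
Lemma \ref{lem:twist}(1), the functor $\Ca\Cu$ is an extension of
$\id\{-2\}[1]$ and $\id\{2\}[-1]$. These two facts give (4), once
finite-dimensionality is known.

\subsubsection*{Finite-dimensionality}
By \eqref{eq:skein} we may assume that $\Gamma$ has no crossings. We induct on
the number of components. Suppose some component bounds a disk. Take an
innermost one, and isotope it to a small circle $\Ca x^m\Cu$ in a region
colored $E$. By Lemma \ref{lem:twist}(1), its contribution is an extension of
shifts of symmetric powers of the vector bundle $E/zE$. If there are no other
components, $[\Gamma]$ is therefore a finite extension of shifts of
$\delta^{\boxtimes k}$, by Lemma \ref{lem:rigid}. Otherwise the region is
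adjacent to another component, with a color $E'$ on its far side, and $E/zE$
is an extension of shifts of $x(E,E')^{\pm1}$. So $[\Gamma]$ is a finite
extension of shifts of the sheaves of diagrams with one component fewer and
some additional arrows.

We may thus assume that no component bounds a disk. Isotope the components
that are parallel to the boundary into the collars. Each becomes a layer
$\Ca x^m\rho\Cu$. By Lemma \ref{lem:rigid}, the rest of the diagram gives a
finite sum of shifts of $\delta^{\boxtimes k}$. Finite-dimensionality now
follows from Theorem \ref{thm:fill}(3).

\subsubsection*{Links in a ball}
Lemma \ref{lem:rigid} and Theorem \ref{thm:fill}(2) give
$\Kh(Y,\emptyset)=\C$. Now let $\Gamma$ be a diagram without arrows in a small
disk. The colorings of the complement of the disk have a single $\C$-point,
with color $E^0$. So $[\Gamma]$ depends only on the restriction of the sheaf
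of the disk to the part of $\cP_0$ lying over the open cell
$\Gr^\circ\ni E^0$.

The kernel of evaluation $SL_2(\C[z^{-1}])\to SL_2(\C)$ at $z=\infty$ acts
simply transitively on $\Gr^\circ$. This identifies that part of $\cP_0$ with
$\Gr^\circ\times\Omega$, where $\Omega=\{E^0\}\times_{\Gr}\{E^0\}$, and
identifies the sheaf of the disk with $\omega_{\Gr^\circ}\boxtimes Z_\Gamma$
for some $Z_\Gamma\in\cI(\Omega)$. Hence $\Kh(Y,L)$ is the cohomology of
$\Psi(Z_\Gamma)$, for a functor $\Psi:\cI(\Omega)\to\cI(\pt)$ that does not
depend on $\Gamma$. The empty diagram gives the skyscraper sheaf
$Z_\emptyset$, and $\Psi(Z_\emptyset)=\C$.

The category $\cI(\Omega)$ is generated by $Z_\emptyset$, so $\Psi$ is
determined by $\Psi(Z_\emptyset)$ as a module over $\End(Z_\emptyset)$. The
cohomology of this algebra is the symmetric algebra on
$z^{-1}\fsl_2[z^{-1}]$, placed in cohomological degree two. It is $\C$ in
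weight zero and has no negative weights. So the module structure on $\C$ is
unique, and $\Psi$ is isomorphic to the global sections functor.

By base change, the global sections of $Z_\Gamma$ are computed by composing
the functors $\Cu_i$, $\Ca_i$, and $\sigma_i^{\pm1}$ on the projective
varieties of chains $E^0\sim E_1\sim\cdots\sim E_n$. These are the varieties
of Cautis and Kamnitzer, and up to shifts these are their cups, caps, and
spherical twists. They prove that the resulting homology satisfies
$H_{\rm alg}^{i,j}\cong H_{\rm Kh}^{i+j,j}$, where the right side is Khovanov
homology over $\C$ \cite{CK}. Our weight is twice theirs. Its sign is fixed by
the value on the unknot, and the choice between a link and its mirror is fixed
by property (4). This proves (3), and completes the proof of Theorem
\ref{thm:main}. \qed

\subsection{Example: regular fibers}

A regular fiber has the diagram $\Ca x^{-1}\Cu$. By Lemma \ref{lem:twist}(1),
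this layer tensors with a shift of $E/zE$, where $E$ colors the surrounding
region. So a link consisting of $m$ regular fibers has homology of dimension
$2^m$, concentrated in a single bidegree. The $m$-component unlink has the
same total dimension, but for $m>0$ its homology occupies several bidegrees.
In particular, the homology distinguishes a regular fiber from the unknot in
every $Y$ covered by Theorem \ref{thm:main}, including the Poincar\'e sphere.

\subsection{Example: horizontal curves}

Suppose $\Sigma$ is orientable, and let $\Gamma$ consist of $m$ parallel
copies of an essential simple closed curve that is not parallel to the
boundary, with any arrows. By the proof of Lemma \ref{lem:rigid}, its
colorings are the walks of length $m$ on $\Z$ that start and end at zero. So
the homology vanishes for $m$ odd, and has dimension $\binom{m}{m/2}$ for $m$
even.

\end{document}
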